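# The MDS conjecture and the uniqueness of Reed–Solomon codes in characteristic at least five

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $q$ be a power of a prime $p\ge5$. We prove the MDS conjecture over $\mathbb F_q$: a linear MDS code of dimension $2\le k\le q$ has length at most $q+1$. We also settle the case of equality: for $2\le k\le q-1$, every MDS code of length $q+1$ is a Reed–Solomon code. Equivalently, every $(q+1)$-arc is a normal rational curve. In characteristic $3$ we obtain this classification when $\min(k,q+1-k)\le q/3$.

## 1. Introduction

Let $q$ be a power of a prime $p$. An *arc* in $\mathbb F_q^k$ is a family of at least $k$ vectors, any $k$ of which are linearly independent. Arcs of size $n$ are the columns of generator matrices of linear $[n,k]$ MDS codes. The standard example is the *normal rational curve* (NRC)
$$\{(1,t,\dots,t^{k-1}):t\in\mathbb F_q\}\cup\{(0,\dots,0,1)\},$$
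taken up to projective equivalence. Its subsets give the generalized Reed–Solomon codes.

In 1955 Segre [14] asked how large an arc can be, and when every arc of size $q+1$ is an NRC. The *MDS conjecture* states that $n\le q+1$ for $2\le k\le q$, except when $q$ is even and $k\in\{3,q-1\}$.

These questions underlie the deep-hole problem for Reed–Solomon codes, studied by Cheng and Murray [8] and by Cafure, Matera and Privitelli [5]. A word is at distance $n-k$ from an $[n,k]$ MDS code exactly when its syndrome extends the arc formed by the columns of a parity-check matrix. For full-length codes, the Cheng–Murray conjecture is therefore the case of Segre's second question in which $q$ of the points already lie on an NRC. That case was recently settled by Fang [11], and for large $q$ by Chen and Huang [7]. We treat arbitrary arcs.

### Previous results

The dual of an MDS code is MDS, so each range below has a dual range.

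* Ball [1] proved the MDS conjecture for $k\le p$, hence over prime fields. Ball and De Beule [2] reached $k\le 2p-2$ over non-prime fields.
* For odd $q$, Voloch [16] and Ball and Lavrauw [3] reached $k$ of order $\sqrt{pq}$ for non-square $q$ and $\sqrt q$ for square $q$, respectively.
* In 2026 Chen and Huang [6] proved the conjecture for $p=2$. They also cite an independent report of this case by Kumar.
* In 2026 Fan [10] proved it for odd $p$ and
$$k\le \frac{(p-2)q+6p-10}{2p-3},$$
a threshold that arose from conjectures of Ball and Chowdhury [9]. This leaves about $q/(2p-3)$ dimensions around $k=q/2$.

Less was known about Segre's second question. For odd $q$, the known general classifications of $(q+1)$-arcs go no further than $k\le4$, $k\le p$, square-root ranges as above, and their duals; see the survey [4]. Glynn [12] found a $10$-arc in $\mathbb F_9^5$ that is not an NRC.

### New results

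**Theorem 1.** *Let $p\ge5$ and $2\le k\le q$. Every arc in $\mathbb F_q^k$ has at most $q+1$ elements.*

**Theorem 2.** *Let $2\le k\le q-1$. Suppose that $p\ge5$, or that $p=3$ and $\min(k,q+1-k)\le q/3$. Then every arc of size $q+1$ in $\mathbb F_q^k$ is a normal rational curve.*

**Corollary 3.** *Let $p\ge5$ and $2\le k\le q-2$. A $[q,k]$ MDS code over $\mathbb F_q$ has covering radius $q-k$ if and only if it is a generalized Reed–Solomon code. In that case its deep holes form a single coset, up to scalars.*

We do not prove the whole MDS conjecture. For $p=3$ our argument gives a short proof of Fan's range $k\le q/3+2$, and no more. After Theorem 1 and [6], any counterexample must have $p=3$ and $q/3+2<k<2q/3$. Glynn's arc shows that Theorem 2 needs some restriction when $p=3$.

### Method

Using the Cartier operator, we attach to an arc a family of linear functionals on the algebras $\mathbb F_q[z_w]/(z_w^{b_w+1})$. They vanish on multiples of $\ell=\sum z_w$, respect the linear relations of the arc, and are nonzero on certain monomials. When all $b_w\le1$, this is a form of the equations that Ball derived from Segre's lemma of tangents. The new ingredient is to allow $b_w=2$.

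These algebras fit into a Koszul-type complex, through which we chase a monomial by applying $\ell^{p-1}$ and $\ell$ alternately. Such an alternation is also used by Fan [10], for inclusion matrices, and goes back to the modular homology of Mnukhin and Siemons [13]. Each step of the chase raises the degree by $p/2$ on average. Once $b_w=2$ is allowed, the bound on the degrees in which homology can occur rises by only $2$ per step. So for $p\ge5$ the chase is never obstructed.

Apart from elementary algebra, the proofs use only MDS duality and Segre's theorem [15] that, for odd $q$, every $(q+1)$-arc in $\mathbb F_q^3$ is a conic.

### Notation

From now on $p$ is odd, $K=\mathbb F_q$ and $r=k-1$. Let $V$ be the space of linear forms in $K[X]=K[X_1,\dots,X_k]$. Let $(x_w)_{w\in S}$ be an arc in $V$, with $n=|S|\ge k+2$. We call the elements of $S$ points. The associated code is
$$C=\{(x_w(\xi))_{w\in S}:\xi\in K^k\}.$$
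Any $k$ coordinates of a codeword can be prescribed freely. A *relation* is a vector $c\in K^S$ with $\sum c_wx_w=0$.

We use multi-index notation, write $\varepsilon_w$ for the unit vectors, and identify subsets of $S$ with their indicator vectors. A *weight* is a vector $b\in\{0,1,2\}^S$. A point $w$ is *simple* if $b_w=1$ and *double* if $b_w=2$. Put
$$A_b=K[z_w:w\in S]/(z_w^{b_w+1}:w\in S),\qquad \ell=\sum_{w\in S}z_w .$$
The algebra $A_b$ is graded, has top degree $|b|=\sum b_w$, and satisfies $\ell^p=0$. For $b'\le b$ there is a natural surjection $A_b\to A_{b'}$. We use the same letter for an element and its image.

## 2. The functionals attached to an arc

Let $Y=K[y_w:w\in S]/(\sum_w c_wy_w:c\in C)$, a polynomial ring in $n-k$ variables. For an ordered $r$-subset $B\subset S$, define $\xi_B\in K^k$ by $v(\xi_B)=\det((x_w)_{w\in B},v)$ for $v\in V$. Then $x_w(\xi_B)=0$ if and only if $w\in B$.

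**Lemma 2.1.** *There is a bilinear form $\sigma:K[X]_{n-k-1}\times Y_r\to K$ such that, for every $r$-subset $B$,*
$$\sigma(g,y^B)=\frac{g(\xi_B)}{\prod_{w\notin B}x_w(\xi_B)}.\tag{2.1}$$
*Moreover $\sigma(x_wg',y_w\eta)=0$ for all $w\in S$, $g'\in K[X]_{n-k-2}$ and $\eta\in Y_{r-1}$.*

*Proof.* First, every monomial $y^\gamma$ of degree $r$ is a linear combination of squarefree monomials $y^B$ with $B\supseteq\operatorname{supp}\gamma$. Indeed, if $\gamma_a\ge2$, choose $c\in C$ with $c_a=1$ that vanishes on the rest of $\operatorname{supp}\gamma$. Replacing one factor $y_a$ by $-\sum_{w\notin\operatorname{supp}\gamma}c_wy_w$ enlarges the support, and we iterate. Hence the last assertion of the lemma follows from (2.1).

Let $\Sigma$ be the space of functions $\rho$ on $r$-subsets satisfying
$$\sum_{u\notin A}c_u\,\rho(A\cup u)=0\quad\text{whenever }|A|=k-2,\ c\in C,\ c|_A=0.\tag{2.2}$$
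Evaluation on squarefree monomials maps $Y_r^*$ injectively into $\Sigma$.

Fix two points $a,a'$, and suppose that $\rho\in\Sigma$ vanishes on the sets avoiding both. For $A$ avoiding both points, apply (2.2) with $(c_a,c_{a'})=(1,0)$ or $(0,1)$. This shows that $\rho$ vanishes on the sets containing exactly one of them. Now take $a'\in A$, $a\notin A$ and $c_a=1$ to get $\rho=0$. Thus $\dim\Sigma\le\binom{n-2}{r}=\dim Y_r$, and so $Y_r^*\cong\Sigma$.

The right side of (2.1) has degree $-2$ in $\xi_B$, so it does not depend on the order of $B$. It remains to check that it satisfies (2.2). Choose coordinates so that the forms indexed by $A$ are $X_1,\dots,X_{k-2}$. Modulo these forms write $x_u=\alpha_uX_{k-1}+\beta_uX_k$. Up to a common factor, $\xi_{A\cup u}=(0,\dots,0,-\beta_u,\alpha_u)$, and $c_u$ is a linear function of this vector. So the sum in (2.2) has the form
$$\sum_{u\notin A}\frac{G(-\beta_u,\alpha_u)}{\prod_{w\notin A\cup u}(\alpha_u\beta_w-\beta_u\alpha_w)},$$
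with $N=n-k+2$ terms and $G$ a binary form of degree $N-2$. This rational function of the pairs $(\alpha_w,\beta_w)$ is homogeneous of degree $-1$ in each pair. When all $\alpha_w=1$, it vanishes by Lagrange interpolation. Hence it vanishes identically. ∎

The *Cartier operator* $\Phi:K[X]\to K[X]$ is the $K$-linear map that sends $X^{qa}(X_1\cdots X_k)^{q-1}$ to $X^a$ and all other monomials to $0$. Because $K=\mathbb F_q$, we have
$$\Phi(G^qF)=G\,\Phi(F).\tag{2.3}$$
Also, for $\xi\in K^k$,
$$\Phi(F)(\xi)=\text{the coefficient of }(X_1\cdots X_k)^{q-1}\text{ in }F(\xi+X).\tag{2.4}$$
Both identities can be checked on monomials.

Put $D_0=q+2k-1-n$. Let $h\in K[X]$ be homogeneous, let $b$ be a weight with $|b|=D_0+\deg h$, and let $|\gamma|=r$. Define
$$\Lambda(h;b,z^\gamma)=\sigma\Big(\Phi\Big(h\prod_{w\in S}x_w^{\,q-1-b_w+\gamma_w}\Big),\ y^\gamma\Big).$$
The argument of $\Phi$ has degree $q(n-k-1)+(q-1)k$, so this makes sense. It is linear in $h$, and we extend it linearly in the last argument.

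If $\gamma_w>b_w$ for some $w$, then $x_w^q$ divides the argument of $\Phi$ and $y_w$ divides $y^\gamma$. The value is then $0$, by (2.3) and Lemma 2.1. Therefore $\Lambda(h;b,\cdot)$ is a linear functional on the degree-$r$ part of $A_b$.

**Proposition 2.2.** *The following hold whenever the degrees are as required above.*

1. $\Lambda(h;b,\ell g)=0$.
2. *If $b_w\ge1$, then* $\Lambda(x_wh;b,f)=\Lambda(h;b-\varepsilon_w,f)$.
3. *If $|B|=r$, all points of $B$ are simple, and $h(\xi_B)\ne0$, then* $\Lambda(h;b,z^B)\neq0$.
4. *If $c\in C$ vanishes at the double points of $b$, then* $\sum_{w:\,b_w\le1}c_w\Lambda(h;b+\varepsilon_w,z_wg)=0$.

*Proof.* Part (2) is immediate from the definition.

For (1) and (4), take $g=z^\gamma$ and put $F=h\prod x_w^{q-1-b_w+\gamma_w}$. The expression in (1) is $\sum_w\sigma(\Phi(x_wF),y_wy^\gamma)$. It vanishes because $\sum_wx_w\otimes y_w=0$ in $V\otimes Y_1$. The expression in (4) is $\sigma(\Phi(F),y^\gamma\sum c_wy_w)=0$.

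In (3), the argument of $\Phi$ is $F=G\prod_{w\in B}x_w^{q-1}$, where $G(\xi_B)\ne0$ and $\deg G=q(n-k-1)+q-1$. Complete $(x_w)_{w\in B}$ to a basis of $V$ by a form $x_0$ with $x_0(\xi_B)=1$. The ideal $(X_1^q,\dots,X_k^q)$ is generated by the $q$-th powers of any basis of $V$. Modulo this ideal,
$$F(\xi_B+X)\equiv G(\xi_B)(1+x_0)^{q-1}\prod_{w\in B}x_w^{q-1}.$$
The component of top degree $k(q-1)$ is nonzero, so $\Phi(F)(\xi_B)\neq0$ by (2.4). Now apply (2.1). ∎

## 3. Multiplication by $\ell$

A *string* of length $a$ is a graded $K[\ell]$-module with basis $f,\ell f,\dots,\ell^{a-1}f$, where $\ell^af=0$. A string in $A_b$ is *centred* if its lowest and highest degrees add up to $|b|$. The next lemma is the familiar Clebsch–Gordan rule in characteristic $p$.

**Lemma 3.1.** *The module $A_b$ is a direct sum of strings of length $p$ and centred strings of length less than $p$. If $p=3$ and $b$ has a double point, then all the strings have length $p$.*

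*Proof.* Let $J$ be a string of length $a$ generated by $f$, and let $\ell+z$ act on $J\otimes K[z]/(z^2)$. If $a=p$, this module is an extension of two free $K[\ell]/(\ell^p)$-modules, so it is free.

If $a<p$, put $f'=\ell f-(a-1)zf$. Then
$$(\ell+z)^{i+1}f=\ell^{i+1}f+(i+1)z\ell^if,\qquad(\ell+z)^if'=\ell^{i+1}f+(i+1-a)z\ell^if .$$
Since $a\ne0$ in $K$, the elements $f$ and $f'$ generate complementary strings of lengths $a+1$ and $a-1$. Both are centred if $J$ is. By induction, this proves the first assertion for weights without double points.

The case $a=2$ shows that $K[z]/(z^3)$ is a graded direct summand of $K[z',z'']/(z'^2,z''^2)$, with $z$ acting as $z'+z''$. So any $A_b$ is a direct summand of an algebra with $|b|$ square-zero variables. The Krull–Schmidt theorem now gives the first assertion in general.

If $p=3$ and $b_w=2$, filter $A_b$ by degree in the other variables. The quotients are sums of copies of $K[z_w]/(z_w^3)$, so $A_b$ is free over $K[\ell]/(\ell^3)$. ∎

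**Corollary 3.2.** *Let $f\in A_b$ be homogeneous of degree $i$.*

1. *If $\ell^af=0$ with $1\le a<p$, and $2i\ge|b|+p-a$, then $f\in\ell^{p-a}A_b$.*
2. *If $\ell^{p-1}f=0$ and $\lambda=|b|-2i\ge0$, then $f$ is congruent modulo $\ell A_b$ to an element of degree $i$ killed by $\ell^{\lambda+1}$.*

*Proof.* It suffices to consider one string. In a string of length $p$ we have $\ker\ell^a=\operatorname{im}\ell^{p-a}$, which gives both claims. A centred string that meets degree $i$ starts in degree at most $|b|-i$, which gives (1). It either starts below degree $i$, or starts in degree $i$ and has length $\lambda+1$. This gives (2). ∎

## 4. A complex built from the relations of the arc

In this section $S$ is any arc of size $n$, and $D$ is an integer with
$$k-1\le D\le\min(n,2k-1).\tag{4.1}$$
Let $R_b$ be the space of relations supported in $\operatorname{supp}b$. For $j\ge0$ put
$$T_j=\bigoplus_{|b|=D+j}\ {\textstyle\bigwedge^j}R_b\otimes A_b ,$$
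the sum being over weights, and put $T_{-1}=0$. Note that $T_j=0$ for $j>n-k$.

Let $\iota_w$ denote contraction with the $w$-th coordinate. Define $d:T_j\to T_{j-1}$ by
$$d(\omega\otimes f)=\sum_{w\in\operatorname{supp}b}\iota_w\omega\otimes f,$$
where the $w$-th term is placed in the summand of weight $b-\varepsilon_w$. This is legitimate because $\iota_w\omega$ lies in the exterior algebra of $\{c\in R_b:c_w=0\}\subseteq R_{b-\varepsilon_w}$. Contractions anticommute, so $d^2=0$. Also $d$ commutes with $\ell$.

"Degree" will always mean degree in the variables $z_w$. The complex is the direct sum of the subcomplexes $T^\gamma$ belonging to the monomials $z^\gamma$, where
$$T^\gamma_j=\bigoplus_{b\ge\gamma,\ |b|=D+j}{\textstyle\bigwedge^j}R_b .$$

**Lemma 4.1.** *Suppose $|\operatorname{supp}\gamma|\ge k$. Let $\zeta\in T_j^\gamma$ satisfy $d\zeta=0$ and involve only weights with at most $m$ double points.*

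1. *If $m=0$ and $D+j<n$, then $\zeta=d\eta$ for some $\eta\in T^\gamma_{j+1}$ involving only weights without double points.*
2. *If $|\gamma|>D+2j-(n-k)$, then $\zeta=d\eta$ for some $\eta\in T^\gamma_{j+1}$ involving only weights with at most $m+1$ double points.*

*Proof.* Put $M=1$ in case (1) and $M=2$ in case (2). We work in the subcomplex of weights with all $b_w\le M$.

Choose a $k$-subset $J\subseteq\operatorname{supp}\gamma$ containing as many points with $\gamma_w=2$ as possible, and order the set $O=S\setminus J$. For $w\in O$, let $c^w$ be the relation supported on $J\cup w$ whose $w$-th coordinate is $1$. For $b\ge\gamma$, the $c^w$ with $w\in O\cap\operatorname{supp}b$ form a basis of $R_b$. So our complex has a basis consisting of the elements
$$[b,I]={\textstyle\bigwedge_{w\in I}}c^w\ \text{ in weight }b,\qquad I\subseteq O\cap\operatorname{supp}b .$$

Write $d=d'+d''$, where $d'$ collects the terms with $w\in O$ and $d''$ those with $w\in J$. Since $\gamma\ge1$ on $J$, each nonzero term of $d''$ turns a double point of $J$ into a simple point.

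Call $w\in O$ *movable* in $[b,I]$ if either $w\notin I$ and $b_w<M$, or $w\in I$ and $b_w>\gamma_w$. Then
$$d'[b,I]=\sum_{w\in I\text{ movable}}\pm[b-\varepsilon_w,I\setminus w],$$
and every term on the right has the same movable points as $[b,I]$.

We claim that every basis element with $|I|=j$ has a movable point. Otherwise $b_w=M$ on $O\setminus I$, and each case gives a contradiction.

* In case (1), $b$ is identically $1$, so $D+j=n$.
* In case (2), suppose first that $\gamma\le1$ on $O$. Then $D+j-|\gamma|=|b|-|\gamma|\ge|O\setminus I|=n-k-j$, contrary to the hypothesis.
* In case (2), suppose instead that $\gamma_w=2$ for some $w\in O$. By the choice of $J$, we have $\gamma=2$ on $J$. So $b=2$ outside $I$, and $D+j\ge2n-j$. Since $j\le n-k$, this gives $D\ge2k$, contrary to (4.1).

Define a linear map $H$ as follows. If $w$ is the first movable point of $[b,I]$ and $w\notin I$, let $H[b,I]$ be $c^w\wedge[b,I]$, placed in weight $b+\varepsilon_w$. In all other cases let $H[b,I]=0$. Then $d'H+Hd'$ is the identity on every basis element with a movable point, and hence on the whole $j$-th term.

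For a cycle $\zeta$ it follows that
$$\zeta-dH\zeta=N\zeta,\qquad\text{where } N=-(Hd''+d''H).$$
In particular $N\zeta$ is again a cycle. The operator $N$ lowers $\sum_{w\in J}b_w$, so it is nilpotent. Therefore $\zeta=d\eta$ with $\eta=H\sum_{i\ge0}N^i\zeta$.

Finally, $H$ creates at most one double point, and none if $M=1$, while $d''$ removes one. So $N$ does not increase the number of double points, and $\eta$ has the required form. ∎

**Proposition 4.2.** *Assume (4.1). If $p=3$, assume also that $n\ge2D-k$. Put*
$$j_0=\Big\lfloor\frac{2(D-r)}{p-2}\Big\rfloor,\qquad m=\max(0,\,D+j_0-n).$$
*Let $B\subseteq G\subseteq S$ with $|B|=r$ and $|G|=D$. Then $z^B\in A_G\subseteq T_0$ is congruent modulo $dT_1$ to an element of degree $r$ that is killed by $\ell^{p-1}$ and involves only weights with at most $m$ double points.*

*Proof.* Put $a_j=p-1$ for even $j$ and $a_j=1$ for odd $j$. Let $s_j=a_0+\dots+a_{j-1}$, so that $s_j\ge jp/2$. We first check that
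$$r+s_{j+1}>D+2j-(n-k)\qquad(0\le j\le n-k).\tag{4.2}$$
This is equivalent to $s_{j+1}-2(j+1)>D-n-1$. For $p\ge5$, the left side is positive and the right side is negative. For $p=3$, the left side is at least $-(n-k+1)/2$, which exceeds $D-n-1$ because $n\ge2D-k$.

*Going up.* Starting from $v_0=z^B$, we construct $v_j\in T_j$ of degree $r+s_j$ with
$$dv_{j+1}=\ell^{a_j}v_j .$$
The right side is a cycle. This is trivial for $j=0$, and for $j\ge1$ its boundary is $\ell^pv_{j-1}=0$.

We solve the equation one monomial $z^\gamma$ at a time, so that $v_{j+1}$ involves only monomials occurring in $\ell^{a_j}v_j$. The monomials in $\ell^{p-1}v_0$ are squarefree of degree at least $k$, and all later monomials are multiples of these. So $|\operatorname{supp}\gamma|\ge k$ throughout. We use Lemma 4.1(1) while $D+j<n$. Afterwards we use Lemma 4.1(2), which applies by (4.2). For $j>n-k$ there is nothing to solve.

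The weights in $v_j$ have at most $\max(0,D+j-n)$ double points. If $v_j\ne0$, then $r+s_j\le D+j$, so $j\le j_0$. Hence all the $v_j$ lie in the subcomplex $T'$ of weights with at most $m$ double points.

*Going down.* For $j=j_0,\dots,0$ we construct $v'_{j+1}\in T'_{j+1}$ of degree $r+s_j$ with
$$\ell^{a_j}(v_j-dv'_{j+1})=0.\tag{4.3}$$
For $j=j_0$, take $v'_{j+1}=0$. Suppose that (4.3) holds for some $j\ge1$. We have $D\le2r+1$, $s_j\ge j+1$ and $s_j\ge a_{j-1}$, so
$$2(r+s_j)\ge(D+j)+a_{j-1}.$$
Since $a_{j-1}=p-a_j$, Corollary 3.2(1), applied in each weight, gives $v'_j\in T'_j$ with
$$v_j-dv'_{j+1}=\ell^{a_{j-1}}v'_j.$$
Applying $d$ gives (4.3) for $j-1$.

The required element is $v_0-dv'_1$. ∎

**Corollary 4.3.** *Let $S'\subseteq S$, let $h=\prod_{w\in S\setminus S'}x_w$, and put $D=D_0+\deg h$. Suppose that the arc $S'$ and the integer $D$ satisfy the hypotheses of Proposition 4.2, and let $m$ be the bound given there. Then there are a weight $b$ supported in $S'$, with $|b|=D$ and at most $m$ double points, and an element $f\in A_b$ of degree $r$, such that*
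$$\ell^{p-1}f=0\qquad\text{and}\qquad\Lambda(h;b,f)\ne0.$$

*Proof.* Form the complex $T$ for $S'$. The functionals $\Lambda(h;b,\cdot)$ together define a functional on the degree-$r$ part of $T_0$. It vanishes on boundaries, because for $c\in R_b$ Proposition 2.2(2) gives
$$\sum_wc_w\Lambda(h;b-\varepsilon_w,f)=\Lambda\Big(h\sum_wc_wx_w;\,b,f\Big)=0.$$
It is nonzero on $z^B\in A_G$ by Proposition 2.2(3). So it is nonzero on some component of the element given by Proposition 4.2. ∎

## 5. Proof of Theorem 1

Suppose that there is an arc of size $n=q+2$ in dimension $2\le k\le q$. Passing to the dual code if necessary, we may assume $2\le k\le n/2$. Then $D_0=2k-3$ satisfies (4.1).

Corollary 4.3 with $S'=S$ gives a weight $b$ with $|b|=2r-1$, and $f\in A_b$ of degree $r$, such that $\ell^{p-1}f=0$ and $\Lambda(1;b,f)\ne0$. By Corollary 3.2(1), $f\in\ell A_b$. This contradicts Proposition 2.2(1). ∎

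For $p=3$ the same proof works when $q+2\ge3k-6$, that is, when $k\le q/3+2$.

## 6. Proof of Theorem 2

### 6.1 Classical facts on normal rational curves

For $E\subset S$, let $S/E$ be the arc formed by the images of the remaining points in $V/\langle x_e:e\in E\rangle$.

Consider an arc with at least $\kappa+2$ points in $K^\kappa$, where $\kappa\ge2$. Take $\kappa$ of its points as the standard basis. Every other point $w$ then has nonzero coordinates. Products and quotients of vectors are taken coordinatewise. By the arc property, the matrix with columns $1/w$ has all its $2\times2$ minors nonzero.

The NRCs through the coordinate points are exactly the curves $t\mapsto(1/L_1(t):\dots:1/L_\kappa(t))$, where the $L_i$ are pairwise non-proportional binary linear forms. So the arc lies on an NRC if and only if this matrix has rank $2$. This is the well-known Cauchy matrix criterion. It has three consequences.

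* **(N1)** If $|G|\ge\kappa+2$ and $G\cup v$ lies on an NRC for every point $v$, then the whole arc does. To see this, choose the basis inside $G$.
* **(N2)** If $\kappa\ge4$ and the projections from two distinct points lie on NRCs, then so does the arc. To see this, put both points in the basis. Deleting either of their rows leaves rank $2$, and the remaining $\kappa-2$ rows already have rank $2$.
* **(N3)** An arc lies on an NRC if and only if the arc of the dual code does, since duality transposes the matrix up to sign.

An arc of $2\kappa$ points in $K^\kappa$ is *self-associated* if there are scalars $\mu_w$, not all zero, such that $\sum_w\mu_wc_wc'_w=0$ for all relations $c,c'$. All the $\mu_w$ are then nonzero, because any two points form the intersection of the supports of two relations.

The next lemma is a form of Castelnuovo's lemma.

**Lemma 6.1.** *An arc of $2\kappa+1$ points in $K^\kappa$ with two distinct self-associated subsets of size $2\kappa$ lies on an NRC.*

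*Proof.* Write the subsets as $J\cup O\cup a$ and $J\cup O\cup a'$, where $J$ is the standard basis and $|O|=\kappa-1$. Let $\mu,\mu'\in K^\kappa$ be the restrictions to $J$ of the two systems of scalars.

The relations supported on $J\cup w$ and $J\cup w'$ show that $\mu w$ is orthogonal to $w'$, for distinct $w,w'\in O\cup a$. The same holds for $\mu'$ on $O\cup a'$. Thus $\mu a$ and $\mu'a'$ are both orthogonal to $O$, and we may scale so that $\mu'=\mu a/a'$.

For $w\in O$, the vectors $\mu w$, $\mu'w$ and $\mu a$ are orthogonal to the $\kappa-2$ independent vectors of $O\setminus w$. So they are linearly dependent. Dividing by $\mu wa$ shows that $1/a$, $1/a'$ and $1/w$ are dependent. Since $1/a$ and $1/a'$ are independent, the matrix has rank $2$. ∎

### 6.2 Producing self-associated sets

Now let $n=q+1$, so that $D_0=2k-2$. By (N3) we may assume $k\le(q+1)/2$. The case $k=2$ is trivial and $k=3$ is Segre's theorem, so we assume $k\ge4$.

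**Lemma 6.2.** *Let $b$ be a weight with $|b|=2k-1$, with set of simple points $G$ and set of double points $E$. Let $u\notin\operatorname{supp}b$. Suppose that $\ell^{p-1}f=0$ and $\Lambda(x_u;b,f)\ne0$ for some $f\in A_b$ of degree $r$. Then $G\cup u$ is self-associated in $S/E$.*

*Proof.* Note that $|G\cup u|=2(k-|E|)$. By Corollary 3.2(2) and Proposition 2.2(1), we may assume $\ell^2f=0$ in $A_b$. Put
$$\hat b=b+\varepsilon_u,\qquad F=z_uf-(\ell-z_u)f\in A_{\hat b}.$$
Then $\ell F=0$.

For $a\in\operatorname{supp}\hat b$, the derivative $\partial_a=\partial/\partial z_a$ induces a map $A_{\hat b}\to A_{\hat b-\varepsilon_a}$. Define a linear functional on $V$ by
$$\varphi_a(x)=\Lambda(x;\hat b-\varepsilon_a,\partial_aF).$$

Let $a,w\in\operatorname{supp}\hat b$, where either $a\ne w$, or $a=w$ is a double point. Applying $\partial_a\partial_w$ to $\ell F=0$ gives
$$\partial_aF+\partial_wF+\ell\,\partial_a\partial_wF=0\quad\text{in }A_{\hat b-\varepsilon_a-\varepsilon_w}.$$
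By parts (1) and (2) of Proposition 2.2, it follows that $\varphi_a(x_w)+\varphi_w(x_a)=0$.

Hence, for relations $c,c'$ supported on $E\cup G\cup u$,
$$0=\sum_{a,w}c_ac'_w\big(\varphi_a(x_w)+\varphi_w(x_a)\big)=2\sum_{a\in G\cup u}\varphi_a(x_a)\,c_ac'_a .$$
The first equality holds because $\sum c_ax_a=\sum c'_wx_w=0$. The restrictions of such relations to $G\cup u$ are exactly the relations of $G\cup u$ in $S/E$. Finally, $\varphi_u(x_u)=\Lambda(x_u;b,f)\neq0$. ∎

### 6.3 The case $p=3$

Here $4\le k\le q/3$, so Corollary 4.3 applies with $S'=S$. It gives $b$ and $f$ with $|b|=2k-2$, $\ell^2f=0$ and $\Lambda(1;b,f)\ne0$.

The weight $b$ has no double point, since otherwise $f\in\ell A_b$ by Lemma 3.1. So $b$ is a set $G$ of size $2k-2\ge k+2$. By Corollary 3.2(2) we may assume $\ell f=0$.

Let $v\notin G$, and regard $f$ as an element of $A_{G\cup v}$ not involving $z_v$. There it satisfies $\ell^2f=0$. The functional $x\mapsto\Lambda(x;G\cup v,f)$ is nonzero at $x_v$, so it vanishes at no more than $k-1$ points of the arc. At least $k+1$ points lie outside $G\cup v$, so it is nonzero at two of them.

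By Lemmas 6.2 and 6.1, $G\cup v$ lies on an NRC. By (N1), so does $S$.

### 6.4 The case $p\ge5$

Fix $u\in S$ and put $S'=S\setminus u$. Call a weight $b$ *active* if it is supported in $S'$, has $|b|=2k-1$, and satisfies $\Lambda(x_u;b,f)\ne0$ for some $f\in A_b$ of degree $r$ with $\ell^{p-1}f=0$.

**Step 1. Some active weight has at most $k-3$ double points.**

Apply Corollary 4.3 with $|S'|=q$ and $D=2k-1$. It gives an active weight with at most $\max(0,2k-1+j_0-q)$ double points, where $j_0=\lfloor 2k/(p-2)\rfloor$. Since $k\le(q+1)/2$, it suffices to show that $j_0\le(q-5)/2$.

As $k\ge4$, we have $q\ge7$. If $q=p$, then $j_0\le1\le(q-5)/2$. Otherwise $q\ge25$, and $j_0\le(q+1)/3\le(q-5)/2$.

Let $i\le k-3$ be the least number of double points of an active weight. Let $\mathcal E$ be the family of $i$-subsets that occur as the set of double points of an active weight.

**Step 2. Let $b$ be active, and let $v\in S'$ have $b_v\le1$. Put $b^+=b+\varepsilon_v$. Then $b^+-\varepsilon_w$ is active for all but at most $k-1$ points $w\in\operatorname{supp}b^+$.**

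By Corollary 3.2(2), we can choose $f$ with $\Lambda(x_u;b,f)\ne0$ and $\ell^2f=0$. Write $f=f_0+z_vf_1$, where $f_0$ and $f_1$ do not involve $z_v$, and $f_1=0$ if $b_v=0$.

Put $\ell'=\ell-z_v$. The equation $\ell^2f=0$ implies $\ell'^2f_0=0$ and $\ell'^3f_1=0$. So $\tilde f=f_0+z_vf_1\in A_{b^+}$ is killed by $\ell^4$, and hence by $\ell^{p-1}$.

The functional $x\mapsto\Lambda(x_ux;b^+,\tilde f)$ takes the value $\Lambda(x_u;b^+-\varepsilon_w,\tilde f)$ at $x_w$, for $w\in\operatorname{supp}b^+$. It is nonzero at $x_v$, so it vanishes at no more than $k-1$ points of the arc.

**Step 3. The case $i=0$ and $q=2k-1$.**

Here the weight $S'$ is active. Given $v\in S'$, Step 2 yields two points $w\ne v$ for which $S'+\varepsilon_v-\varepsilon_w$ is active. By Lemmas 6.2 and 6.1, $S/v$ lies on an NRC. This holds for every $v\in S'$, so $S$ lies on an NRC by (N2). We exclude this case from now on.

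**Step 4. For every $E\in\mathcal E$, the arc $S/E$ lies on an NRC.**

Let $b$ be active, with double points $E$ and simple points $G$. Put $\kappa=k-i\ge3$, so that $|G|=2\kappa-1$. Since $|\operatorname{supp}b|=2k-1-i<q$, there are points $v\in S'\setminus\operatorname{supp}b$. Take any such $v$.

By the minimality of $i$, the weight $b+\varepsilon_v-\varepsilon_w$ is inactive for all $w\in E$. By Step 2, it is therefore inactive for at most $\kappa-1$ points $w\in G$. Choose $w\in G$ for which it is active.

By Lemma 6.2, both $G\cup u$ and $(G\setminus w)\cup v\cup u$ are self-associated in $S/E$. By Lemma 6.1, $G\cup u\cup v$ lies on an NRC. Now (N1) applies.

**Step 5. If $e\in E\in\mathcal E$, then $(E\setminus e)\cup w\in\mathcal E$ for some $w\notin E$.**

Let $b$ be active with double points $E$, and let $f$ be as in the definition of an active weight. By Corollary 3.2(1), the image of $f$ in $A_{b-2\varepsilon_e}$ is a multiple of $\ell$. Subtracting a multiple of $\ell$ from $f$ preserves both of its required properties. So we may assume that
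$$f=z_eg,\qquad g\in A_{b^-},\qquad b^-=b-\varepsilon_e .$$
Multiplication by $z_w$ maps $A_{b^-}$ injectively into $A_{b^-+\varepsilon_w}$ and commutes with $\ell$. Hence $g$, and with it every $z_wg$, is killed by $\ell^{p-1}$.

Choose $c\in C$ with $c_e\ne0$ that vanishes on $(E\setminus e)\cup u$. Proposition 2.2(4) gives
$$\sum_{w\notin(E\setminus e)\cup u}c_w\Lambda(x_u;b^-+\varepsilon_w,z_wg)=0 .$$
The term $w=e$ is nonzero. So $b^-+\varepsilon_w$ is active for some $w\notin E\cup u$. By the minimality of $i$, the point $w$ is double in this weight, which proves the claim.

**Step 6. Conclusion.**

We show, by downward induction on $|E'|$, that $S/E'$ lies on an NRC whenever $E'$ is contained in some $E\in\mathcal E$. For $|E'|=i$ this is Step 4.

Otherwise choose $e\in E\setminus E'$, and take $w$ as in Step 5. By induction, $S/(E'\cup e)$ and $S/(E'\cup w)$ lie on NRCs. Since $k-|E'|\ge4$, (N2) shows that $S/E'$ does too.

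Taking $E'=\varnothing$, we conclude that $S$ lies on an NRC. As $|S|=q+1$, it is the whole curve. This proves Theorem 2. ∎

## 7. Proof of Corollary 3

The columns of a parity-check matrix form an arc of size $q$ in $\mathbb F_q^{q-k}$. A word is at distance $q-k$ from the code exactly when its syndrome lies in the span of no $q-k-1$ columns. This says that the syndrome extends the arc to one of size $q+1$.

By Theorem 2, any such extension is an NRC. So such a word exists if and only if the arc lies on an NRC, that is, if and only if the code is a generalized Reed–Solomon code. Since $k\ge2$, the arc has at least $(q-k)+2$ points, so it lies on only one NRC by §6.1. The syndrome must be the missing point of that curve. ∎

## References

1. S. Ball, On sets of vectors of a finite vector space in which every subset of basis size is a basis, *J. Eur. Math. Soc.* 14 (2012), 733–748.
2. S. Ball and J. De Beule, On sets of vectors of a finite vector space in which every subset of basis size is a basis II, *Des. Codes Cryptogr.* 65 (2012), 5–14.
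3. S. Ball and M. Lavrauw, Planar arcs, *J. Combin. Theory Ser. A* 160 (2018), 261–287.
4. S. Ball and M. Lavrauw, Arcs in finite projective spaces, *EMS Surv. Math. Sci.* 6 (2019), 133–172.
5. A. Cafure, G. Matera and M. Privitelli, Singularities of symmetric hypersurfaces and an application to Reed–Solomon codes, arXiv preprint, 2011.
6. B. Chen and J. Huang, On the MDS conjecture in even characteristic, arXiv:2610.28208.
7. B. Chen and J. Huang, Deep holes of full-length Reed–Solomon codes, arXiv:2610.29429.
8. Q. Cheng and E. Murray, On deciding deep holes of Reed–Solomon codes, *TAMC 2007*, LNCS 4484, 296–305.
9. A. Chowdhury, Inclusion matrices and the MDS conjecture, *Electron. J. Combin.* 23(4) (2016).
10. X. Fan, A linear-in-$q$ range of dimensions for the MDS conjecture over $\mathbb F_q$ in odd characteristic, arXiv:2610.03740.
11. W. Fang, The Cheng–Murray conjecture on deep holes of full-length Reed–Solomon codes, arXiv:2610.31531.
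12. D. G. Glynn, The non-classical 10-arc of PG(4,9), *Discrete Math.* 59 (1986), 43–51.
13. V. Mnukhin and J. Siemons, On modular homology in the Boolean algebra, *J. Algebra* 179 (1996), 191–199.
14. B. Segre, Curve razionali normali e $k$-archi negli spazi finiti, *Ann. Mat. Pura Appl.* 39 (1955), 357–379.
15. B. Segre, Ovals in a finite projective plane, *Canad. J. Math.* 7 (1955), 414–416.
16. J. F. Voloch, Complete arcs in Galois planes of non-square order, in *Advances in Finite Geometries and Designs*, Oxford University Press, 1991, 401–406.
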